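\documentclass[12pt,a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[headings]{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question*}{Question}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ol}{\overline}

\begin{document}

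\title[Wild Deligne--Mumford compactifications]{Wild Deligne--Mumford compactifications in large residue characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a separated Deligne--Mumford stack of finite type and dimension~$d$ over a noetherian ring in which $d!$ is invertible is open in a proper stack that is again Deligne--Mumford.
Neither the stabilizers nor the ramification at infinity are assumed to be tame, and mixed characteristic is allowed.
In particular, every proper Deligne--Mumford stack of dimension at most $p-2$ over a $p$-adic field has a proper flat Deligne--Mumford model.
In the same range we prove that wild ramification along a boundary can be removed by a stacky modification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This article concerns a problem of David Rydh on compactifications of stacks.
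By Nagata's theorem \cite{Nag62}, every variety is open in a complete one, and Conrad, Lieblich and Olsson \cite{CLO12} extended this to algebraic spaces.
A separated Deligne--Mumford stack~$\cX$ has a coarse space~$X$, so we can begin by compactifying~$X$.
The difficulty is to continue the stack structure across the boundary.
If $\cX=[W/G]$ for a finite group~$G$, we normalize in~$W$ and take the quotient again.
In general such presentations exist only locally, and the resulting extensions disagree on overlaps because the covers~$W$ ramify differently along the boundary.

In characteristic zero, Rydh \cite{Ryd11a} removes these discrepancies by blowing up and extracting roots of divisors.
His \'etalification theorem is a global form of Abhyankar's lemma.
In arbitrary characteristic it tells us which tame Deligne--Mumford stacks have a tame Deligne--Mumford compactification.
In \cite{Ryd11b} he proposed to treat wild ramification by stacky modifications as well, with \'etalification and compactification as the first two applications.

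\begin{question*}[cf.\ \cite{Ryd11a,Ryd11b}]
Is every separated Deligne--Mumford stack of finite type an open substack of a proper Deligne--Mumford stack?
\end{question*}

It is essential here that the compactification be Deligne--Mumford, and not just an algebraic stack with finite diagonal.
Consider the weighted projective line $\mathcal P(p,p)$ over~$\mathbb Q_p$.
It is geometrically simply connected, so it is not a quotient of an algebraic space by a finite group.
Its obvious proper model over~$\mathbb Z_p$ has the nonreduced stabilizer~$\mu_p$ along the special fiber.
The question asks for a model in which this group specializes to an \'etale group.

We give an affirmative answer when the residue characteristics are zero or larger than the dimension.
The relevant dimension $\dim_R$ is defined in \S\ref{sect:base}.
It is the usual dimension if~$R$ is a field, and the dimension of the generic fiber plus one for a flat stack over a discrete valuation ring.

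\begin{theorem}[Theorem~\ref{compactification}] \label{intro_compactification}
Let~$R$ be a noetherian ring in which $d!$ is invertible and~$\cX$ a separated Deligne--Mumford stack of finite type over~$R$ with $\dim_R\cX\le d$.
Then~$\cX$ is a schematically dense open substack of a proper Deligne--Mumford stack over~$R$.
\end{theorem}

The bound does not depend on the stabilizers, which may be arbitrary $p$-groups in residue characteristic~$p$.
We make no assumption of projectivity, normality, or existence of a global quotient presentation, and we do not use resolution of singularities.
For instance, the theorem applies to $\mathcal P(p,p)$ for every odd~$p$ and to all stacky surfaces over fields of odd characteristic.
The same method yields a wild \'etalification theorem.

\begin{theorem}[Theorem~\ref{etalification}] \label{intro_etalification}
Let~$R$ be an excellent ring in which $d!$ is invertible and $\ol Y\to\ol X$ a morphism of separated algebraic spaces of finite type over~$R$, with~$\ol X$ reduced.
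Assume that its restriction $Y\to X$ over a dense open $X\subseteq\ol X$ is \'etale and that $\dim_R X\le d$.
Then there is a proper morphism $\cX'\to\ol X$ from a Deligne--Mumford stack, which is an isomorphism over~$X$, such that the normalization of $\ol Y\times_{\ol X}\cX'$ in~$Y$ is \'etale over~$\cX'$.
\end{theorem}

As in Temkin's proof of Nagata's theorem \cite{Tem11}, we work on the limit of all compactifications of~$X$.
Quasi-compactness of this limit lets us pass from statements about valuations to statements about a single model; H\"ubner and Temkin use this technique for tame inertia groups in \cite[\S9]{HT26}.
It reduces both theorems to the following problem.
We are given a finite \'etale cover defined only near one valuation~$z$.
We need a \emph{global} condition on valuations that is everywhere locally the splitting of some finite \'etale cover, and that near~$z$ forces the given cover to split.

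Our solution is to cut the cover off outside a small tube around~$z$, constructed in Section~\ref{sect:tubes}.
We describe the cover by a polynomial and perturb it, so that away from the center of the tube no root has multiplicity greater than~$d$.
We then group the roots into clusters of a varying radius.
At~$z$ the radius is so small that the clusters are single roots, and at the edge of the tube it reaches~$1$.
The condition is that inertia fixes every cluster.
The key observation (Section~\ref{sect:clusters}) is that a cluster of at most~$d$ roots contains its mean, which prevents two conjugate roots from lying at distance exactly equal to the radius.
Hence the condition does not jump when clusters merge.
This gives the cut-off theorem of Section~\ref{sect:cutoff}, from which we deduce the main results in Sections~\ref{sect:gluing} and~\ref{sect:applications}.

We do not settle the question in residue characteristic $p\le d$.
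The hypothesis on~$d!$ is used only in Lemma~\ref{no_equality}, and that lemma fails without it (Example~\ref{small_p}).

\section{Preliminaries}

\subsection{The base ring} \label{sect:base}

Throughout, $R$ is a noetherian ring and~$X$ is a separated algebraic space of finite type over~$R$.
We set
\[
 \dim_R X:=\max_\eta\bigl(\dim R/\fp_\eta+\trdeg(k(\eta)/k(\fp_\eta))\bigr),
\]
where~$\eta$ runs through the generic points of~$X$ and~$\fp_\eta$ is the image of~$\eta$ in $\Spec R$.
By the dimension inequality, an $R$-scheme of finite type with a dense open subscheme that is \'etale over~$X$ has dimension at most $\dim_R X$.

A separated Deligne--Mumford stack~$\cX$ of finite type over~$R$ has a coarse space~$X$ as above \cite{KM97}, and we put $\dim_R\cX:=\dim_R X$.
There is an \'etale covering of~$X$ by affine schemes~$V$ such that $\cX_V=[W/G]$, with~$G$ a finite group and~$W$ a scheme finite over~$V$ \cite[Lemma~2.2.3]{AV02}.

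A \emph{torsor} is always a torsor under a constant finite group.
A finite \'etale morphism is \emph{split} if it is a disjoint union of open and closed immersions.
Valuations are written multiplicatively.

\subsection{Models and charts}

By \cite{CLO12}, $X$ is open in an algebraic space~$\ol X$ that is proper over~$R$.
After a blowup, $X$ is the complement of an effective Cartier divisor~$D$.
We write~$\pi$ for a local equation of~$D$.

A \emph{model} is a blowup of~$\ol X$ with center supported in~$D$.
The models form a cofiltered system.
A \emph{chart} is a quasi-compact separated scheme~$\ol V$ that is \'etale over a model, and we denote by $V\subseteq\ol V$ the preimage of~$X$.
To \emph{refine the model} means to pass to a further blowup and to pull back all charts under consideration.
This does not change their open parts~$V$.

A \emph{geometric point}~$z$ is a compatible system of points of all models with values in a separably closed field.
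It is a \emph{boundary point} if it lies over~$D$.
A \emph{neighborhood} of~$z$ is an affine chart together with a lift of~$z$.
The neighborhoods form a cofiltered category, and we set
\[
 \cO_z^+:=\colim\cO(\ol V),\qquad \cO_z:=\colim\cO(V)=\cO_z^+[1/\pi].
\]
The ring~$\cO_z^+$ is strictly henselian, being a filtered colimit of strict henselizations, and~$\pi$ is a nonzerodivisor in it.
Data of finite presentation over these rings spread out to a neighborhood.
The following description is well known (compare \cite{Tem11} and \cite[\S6]{Hue21}).

\begin{lemma} \label{local_rings}
Every finitely generated ideal of~$\cO_z^+$ containing a power of~$\pi$ is principal.
The ring~$\cO_z$ is local and henselian, its maximal ideal~$\fm_z$ is contained in~$\cO_z^+$, and $k(z)^+:=\cO_z^+/\fm_z$ is a strictly henselian valuation ring of $k(z):=\cO_z/\fm_z$.
If~$z$ is a boundary point, then $|\pi|^n\to0$ in the value group of~$k(z)$.
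\end{lemma}

\begin{proof}
If~$z$ is not a boundary point, then $\cO_z^+=\cO_z$ and everything is clear.
So assume that it is.
An ideal as in the statement comes from an ideal~$I$ on a neighborhood~$\ol V$ that is trivial on~$V$.
By the flattening theorem \cite[5.7.9]{RG71}, after refining the model the strict transform of $\mathrm{Bl}_I\ol V$ is flat over the model, hence over~$\ol V$.
It is also proper over~$\ol V$ and an isomorphism over~$V$, so it equals~$\ol V$.
Thus~$I$ has become invertible.

Put $\fm_z=\bigcap_n\pi^n\cO_z^+$.
This is a proper ideal of~$\cO_z$.
If two elements of a local ring generate an invertible ideal, one of them divides the other.
Therefore every element of $\cO_z^+\setminus\fm_z$ divides a power of~$\pi$, and any two such elements are comparable for divisibility.
This proves all assertions except that~$\cO_z$ is henselian.
The pair $(\cO_z^+,\fm_z)$ is henselian, and by \cite[Tag~09XI]{Stacks} this property depends only on the nonunital ring~$\fm_z$.
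\end{proof}

\begin{lemma} \label{compactness}
Let~$T$ be an algebraic space of finite type over a model, and let~$T'$ run through its pullbacks to finer models.
A family of open subsets of the spaces~$|T'|$ whose preimages cover $\lim|T'|$ has a finite subfamily whose preimages cover some~$|T'|$.

In particular, let~$T$ be a chart or a model, and for each geometric point with a lift to~$T$ choose a neighborhood over~$T$.
After refining the model, finitely many of these neighborhoods form an \'etale covering of~$T$.
\end{lemma}

\begin{proof}
The first assertion holds for any cofiltered limit of spectral spaces along spectral maps \cite[Tag~0A2U]{Stacks}.
For the second, note that a point of the limit comes from a geometric point with values in a separable closure of the union of its residue fields.
\end{proof}

\subsection{Valued points}

A \emph{valued point} of~$X$ consists of a strictly henselian valuation ring~$A$ over~$R$, with fraction field~$K$, and an $R$-morphism $\Spec K\to X$.
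It extends uniquely to a morphism from $\Spec A$ to each model \cite[Tag~0A40]{Stacks}.
In particular, $|\pi|$ is well defined.
A valued point of a chart~$\ol V$ is a valued point of~$X$ with a lift $\Spec A\to\ol V$.
Since~$A$ is strictly henselian, valued points lift along \'etale coverings of charts and of models.
By Lemma~\ref{local_rings}, a geometric point~$z$ defines a valued point, with $A=k(z)^+$, of each of its neighborhoods.

We say that a $K$-point of a scheme or stack \emph{splits} a finite \'etale cover if the pullback of the cover to $\Spec K$ is split.

\begin{lemma} \label{splitting}
Let~$\ol V$ be a chart, $W\to V$ finite, and $E\to W$ finite \'etale.
Assume that for every valued point of~$\ol V$, every lift $\Spec K\to W$ splits~$E$.
Then, after refining the model, $E\to W$ is split \'etale locally on~$\ol V$.
\end{lemma}

\begin{proof}
Let~$z$ be a geometric point with a lift to~$\ol V$.
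The scheme $W\times_V\Spec\cO_z$ is a finite disjoint union of henselian local schemes.
The residue field at each closed point is finite over~$k(z)$, so with the unique extension of the valuation it defines a valued point.
Hence~$E$ splits at the closed points, then over~$\cO_z$, and then over a neighborhood of~$z$.
We conclude by Lemma~\ref{compactness}.
\end{proof}

We will form \emph{ultraproducts} of families of valued points indexed by a directed set, always using an ultrafilter that contains all tails.
The ultraproduct of the rings~$A$ is again a strictly henselian valuation ring.
Morphisms to a fixed affine $R$-scheme of finite type, inequality of two such morphisms, and inequalities between absolute values all pass to the ultraproduct.
Lifting the valued points to a fixed affine \'etale covering of~$\ol X$ on which~$\pi$ is defined, we see that the ultraproduct is a valued point of~$X$ and that inequalities involving~$|\pi|$ pass to it as well.

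\subsection{Ramification conditions}

\begin{definition}
A \emph{ramification condition} is a class~$\cC$ of valued points of~$X$ with the following property.
Every geometric point has a neighborhood~$\ol V$ and a torsor $E\to V$ such that a valued point of~$\ol V$ belongs to~$\cC$ if and only if it splits~$E$.
We then say that~$E$ \emph{defines}~$\cC$ on~$\ol V$.
\end{definition}

Taking products of torsors, we see that finite intersections of ramification conditions are ramification conditions.
The local torsors are not required to glue.

\section{Tubes} \label{sect:tubes}

In this section we fix a boundary point~$z$ and construct the region that will support our ramification condition.

Let $x\in X$ be the image of $\Spec k(z)$.
The extension $k(z)/k(x)$ is separable algebraic.
Hence the induced valuation of~$k(x)$ has nonzero topologically nilpotent elements, that is, elements~$f$ with $|f|^n\to0$.
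Together with~$0$ they form the maximal ideal of a valuation ring~$k(x)^\circ$ of rank one.
The center of~$k(x)^\circ$ on~$\ol X$ lies in~$D$, because~$\pi$ is topologically nilpotent in~$k(z)$.

Choose an affine scheme~$U$, \'etale over~$X$, whose fiber over~$x$ is a single point~$u$ with $k(u)=k(x)$ (shrink a neighborhood given by \cite[Tag~0BBP]{Stacks}).
Let $\cO^{\circ\circ}\subseteq\cO_{U,u}$ be the set of elements whose image in~$k(x)$ is topologically nilpotent.
After shrinking~$U$, we fix a unit $\varpi\in\cO(U)^\times$ lying in~$\cO^{\circ\circ}$.
For every $b\in\cO_{U,u}$ we have $\varpi^nb\in\cO^{\circ\circ}$ for large~$n$.

\begin{definition}
A \emph{frame} $(B,\Sigma)$ consists of an affine open neighborhood $\Spec B\subseteq U$ of~$u$ and a finite set $\Sigma\subseteq B$ of elements of~$\cO^{\circ\circ}$ such that $\varpi\in\Sigma$ and $B=R[\Sigma][1/\varpi]$.
Given a valued point of~$X$, a \emph{lift to the tube} of the frame is a lift $\varphi\colon B\to K$ such that
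\[
 \rho(\varphi):=\max_{f\in\Sigma}|\varphi(f)|<1.
\]
\end{definition}

We order frames by shrinking $\Spec B$ and enlarging~$\Sigma$.
They form a directed set, every element of~$\cO^{\circ\circ}$ occurs in some~$\Sigma$, and larger frames have smaller tubes.
The point~$z$ lifts to every tube via $B\to k(x)\subseteq k(z)$.
Any lift~$\varphi$ to the tube satisfies $\varphi(R[\Sigma])\subseteq A$ and $\varphi(B)\subseteq A[1/\varphi(\varpi)]$.

\begin{lemma} \label{good_frames}
For every sufficiently large frame the following hold.
\begin{enumerate}
\item[(i)] There is $m\ge1$ such that $|\pi|^m\le|\varphi(\varpi)|$ for all lifts~$\varphi$ to the tube.
Moreover, $A[1/\varphi(\varpi)]=A[1/\pi]$.
\item[(ii)] A valued point of~$X$ has at most one lift to the tube.
\end{enumerate}
\end{lemma}

\begin{proof}
Both properties pass to larger frames.
We first study a valued point with a lift $\varphi\colon\cO_{U,u}\to K$ that lies in all tubes.
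Consider the prime ideals
\[
 \fp=\bigcap_n\varphi(\varpi)^nA,\qquad \fq=\sqrt{\varphi(\varpi)A}.
\]
Then~$\varphi$ takes values in $A_\fp=A[1/\varphi(\varpi)]$.
If~$b$ vanishes at~$u$, then $b/\varpi^n\in\cO^{\circ\circ}$ for all~$n$, so $\varphi(b)\in\fp$.
Thus~$\varphi$ induces an embedding $k(x)\to k(\fp)$.
If the residue of~$b$ lies in~$k(x)^\circ$, then $b^n\varpi\in\cO^{\circ\circ}$ for all~$n$, so $\varphi(b)\in A_\fq$.
We obtain a homomorphism $k(x)^\circ\to A_\fq/\fp$, which is local because it sends~$\varpi$ to the maximal ideal.

(i). If no frame and no~$m$ satisfy the inequality, take an ultraproduct of counterexamples.
It lies in all tubes and satisfies $|\pi|^m>|\varphi(\varpi)|$ for all~$m$, so $\pi\notin\fq$.
But by separatedness, $\Spec(A_\fq/\fp)\to\ol X$ factors through $\Spec k(x)^\circ$, whose closed point maps to~$D$.
This is a contradiction.
The inequality gives $A[1/\varphi(\varpi)]\subseteq A[1/\pi]$.
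The opposite inclusion holds because $\Spec A[1/\varphi(\varpi)]$ maps to $\Spec B$ and hence to~$X$.

(ii). Otherwise an ultraproduct gives a valued point with two distinct lifts lying in all tubes.
By~(i) they define the same prime~$\fp$.
So we have two $X$-morphisms $\Spec A_\fp\to U$ sending the closed point to~$u$.
They agree on $\Spec k(\fp)$ since $k(u)=k(x)$.
As $U\to X$ is unramified, they are equal, a contradiction.
\end{proof}

From now on, all frames are assumed to satisfy Lemma~\ref{good_frames}.
The next statement says that the tube behaves like a closed subset of the limit of all models.

\begin{proposition} \label{dichotomy}
Let $(B,\Sigma)$ be a frame and~$y$ a geometric point.
\begin{enumerate}
\item[(i)] If~$y$ does not lift to the tube, it has a neighborhood none of whose valued points lift to the tube.
\item[(ii)] If~$y$ lifts to the tube, it has a neighborhood~$\ol V$ with an $X$-morphism $\sigma\colon V\to\Spec B$ such that $\sigma^*\Sigma\subseteq\cO(\ol V)$ and every lift of a valued point of~$\ol V$ to the tube is induced by~$\sigma$.
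\end{enumerate}
\end{proposition}

\begin{proof}
In case~(ii), the lift of~$y$ extends to $\sigma^*\colon B\to\cO_y$ because~$\cO_y$ is henselian.
We have $\sigma^*\Sigma\subseteq\cO_y^+$, and this spreads out to a neighborhood.

Suppose that the assertion fails, in either case.
Choose a counterexample in each member of a cofinal directed system of neighborhoods and take the ultraproduct.
We get a homomorphism $\cO_y^+\to A$ and a lift $\varphi\colon B\to K$ to the tube, which in case~(ii) is not induced by~$\sigma$.
By Lemma~\ref{good_frames}(i), $\pi$ is not a unit in~$A$ and $\varphi(B)\subseteq A[1/\pi]=A_\fp$, where $\fp=\bigcap_n\pi^nA$.
So~$y$ is a boundary point, and $\cO_y\to A_\fp$ is local since $\fm_y=\bigcap_n\pi^n\cO_y^+$.

The reduction of~$\varphi$ modulo~$\fp$ is a point of the \'etale $k(y)$-scheme $\Spec B\times_X\Spec k(y)$.
It therefore factors as $\varphi'\colon B\to K'$ for a finite separable subextension~$K'$ of $k(\fp)/k(y)$.
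The valuation ring $(A/\fp)\cap K'$ contains~$k(y)^+$.
Hence it contains the integral closure of~$k(y)^+$ in~$K'$, which is the valuation ring of the unique extension of the valuation of~$k(y)$.
It follows that $\rho(\varphi')<1$ for this extension, and the same holds for all Galois conjugates of~$\varphi'$.
By Lemma~\ref{good_frames}(ii), applied to a Galois closure of~$K'$, these conjugates coincide.

Thus~$\varphi'$ is a lift of~$y$ itself to the tube.
This is impossible in case~(i).
In case~(ii), it shows that~$\varphi$ and~$\sigma$ agree at the closed point of $\Spec A_\fp$, hence on all of $\Spec A_\fp$.
This is again a contradiction.
\end{proof}

\section{Clusters of roots} \label{sect:clusters}

We need two facts about monic polynomials.
Roots are taken in an algebraic closure and counted with multiplicity.
The first fact is a general position argument of a standard kind.

\begin{proposition} \label{general_polynomial}
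Let~$\Lambda$ be a noetherian ring of dimension at most~$d$, $\fa\subseteq\Lambda$ an ideal, $P\in\Lambda[T]$ monic of degree~$n$, and $N\ge1$.
Then there are a monic $F\in\Lambda[T]$ of degree~$n$ with $F\equiv P\bmod\fa^N$ and an integer $M_0\ge1$ with the following property.
Let $\varphi\colon\Lambda\to A$ be a homomorphism to a henselian valuation ring such that $\rho:=\max_{f\in\fa}|\varphi(f)|$ satisfies $0<\rho<1$.
Then for $M>M_0$, every closed disc of radius~$\rho^M$ contains at most~$d$ roots of~$\varphi(F)$.
\end{proposition}

\begin{proof}
We may assume $n>d$.
Put $\Lambda'=(1+\fa)^{-1}\Lambda$ and $Y=\Spec\Lambda'\setminus V(\fa)$.
All closed points of $\Spec\Lambda'$ lie in~$V(\fa)$, so $\dim Y\le d-1$.
View~$\mathbb A^n_Y$ as the space of monic polynomials of degree~$n$, with coefficients $c_1,\dots,c_n$.
The locus~$Z_0$ of polynomials having a root of multiplicity greater than~$d$ is the image of the finite morphism
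\[
 \mathbb A^1_Y\times_Y\mathbb A^{n-d-1}_Y\longrightarrow\mathbb A^n_Y,\qquad (t,Q)\longmapsto(T-t)^{d+1}Q.
\]
Hence it is closed of dimension at most $(d-1)+(n-d)=n-1$.

We choose the coefficients~$a_i$ of~$F$ successively, in such a way that $Z_i:=Z_{i-1}\cap\{c_i=a_i\}$ contains no generic point of~$Z_{i-1}$.
These finitely many generic points lie over primes~$\fp_j$ not containing~$\fa$.
By prime avoidance there is $h\in\fa^N$ outside all~$\fp_j$.
The positive powers of~$h$ are pairwise distinct modulo each~$\fp_j$, since the elements $1-h^k$ are units in~$\Lambda'$.
So $a_i=c_i(P)+h^k$ works for all but finitely many~$k$.
The dimension drops at every step, whence $Z_n=\emptyset$.

Write $F(T+\epsilon)=\sum_iF^{[i]}(T)\epsilon^i$.
We have shown that the common zeros of $F^{[0]},\dots,F^{[d]}$ in $\Spec\Lambda'[T]$ lie over~$V(\fa)$.
Thus these polynomials generate an ideal containing~$\fa^{M_0}$ for some $M_0\ge1$.
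The homomorphism~$\varphi$ factors through~$\Lambda'$ and the roots~$t$ of~$\varphi(F)$ are integral, so
\[
 \rho^{M_0}\le\max_{i\le d}|\varphi(F)^{[i]}(t)|.
\]
Now $\varphi(F)^{[i]}(t)$ is a sum of products of $n-i$ of the~$n$ differences between~$t$ and the roots.
If $d+1$ roots lie within distance~$\rho^M$ of~$t$ and $i\le d$, each of these products has absolute value at most~$\rho^M$.
This is impossible for $M>M_0$.
\end{proof}

The second fact uses the mean of a set of roots, as in the Tschirnhaus transformation and the tame case of Ax's lemma \cite{Ax70}.

\begin{lemma} \label{no_equality}
Let~$A$ be a strictly henselian valuation ring with fraction field~$K$, in which $d!$ is invertible.
Let $F\in A[T]$ be monic and $0\ne J\in A$.
Assume that $|J|=1$, or that every closed disc of radius~$|J|$ contains at most~$d$ roots of~$F$.
Then for every root~$t$ of~$F$ and every $\gamma\in\Aut(\ol K/K)$,
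\[
 |\gamma t-t|\le|J|\quad\Longrightarrow\quad|\gamma t-t|<|J|.
\]
\end{lemma}

\begin{proof}
Since~$A$ is strictly henselian, $\gamma$ preserves the valuation of~$\ol K$ and acts trivially on its residue field.
As $|t|\le1$, this settles the case $|J|=1$.
In the other case, $\gamma$ permutes the roots in the closed disc of radius~$|J|$ around~$t$.
Their number is invertible in~$A$, so their mean~$c$ lies in this disc, and $\gamma c=c$.
The element $w=(t-c)/J$ is integral, and therefore $|\gamma t-t|/|J|=|\gamma w-w|<1$.
\end{proof}

\begin{example} \label{small_p}
The lemma fails for clusters of~$p$ roots in residue characteristic~$p$.
Take $A=\ol{\mathbb F}_p[[s]]$ and any nonzero $J\in sA$.
The Eisenstein polynomial $T^p-J^{p-1}T-s$ has~$p$ conjugate roots at mutual distance exactly~$|J|$.
\end{example}

\section{Cutting off a cover} \label{sect:cutoff}

From now on we assume that $\dim_RX\le d$ and that $d!$ is invertible in~$R$.

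Let~$z$ be a boundary point and $(B,\Sigma)$ a frame.
Put $\Lambda=R[\Sigma]\subseteq B$ and $\fa=\Sigma\Lambda$.
Since $\Spec B$ is dense in $\Spec\Lambda$, we have $\dim\Lambda\le d$.
Let $F\in\Lambda[T]$ and~$M_0$ have the property stated in Proposition~\ref{general_polynomial}, and fix $M>M_0$.
For a lift~$\varphi$ to the tube, the \emph{clusters} are the classes of roots of~$\varphi(F)$ under the equivalence relation $|t-t'|\le\rho(\varphi)^M$.

\begin{definition}
A valued point belongs to $\cC(F,M)$ if it does not lift to the tube, or if it does and $\Aut(\ol K/K)$ stabilizes every cluster of its unique lift.
\end{definition}

\begin{proposition} \label{cluster_condition}
The class $\cC(F,M)$ is a ramification condition.
If a geometric point~$y$ lifts to the tube, then $\cC(F,M)$ is defined near~$y$ by a torsor with fiber $\Spec L$ at~$y$, where $L/k(y)$ is the Galois extension corresponding to the kernel of the Galois action on the set of clusters.
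\end{proposition}

\begin{proof}
If~$y$ does not lift to the tube, the trivial torsor defines $\cC(F,M)$ near~$y$ by Proposition~\ref{dichotomy}(i).
Otherwise choose~$\ol V$ and~$\sigma$ as in Proposition~\ref{dichotomy}(ii), and view~$F$ as a polynomial over~$\cO(\ol V)$ via~$\sigma$.
The element $\sigma^*\varpi$ is a unit on~$V$, so it divides a power of~$\pi$.
By Lemma~\ref{local_rings} we may assume that the ideal generated by $\sigma^*\Sigma$ in~$\cO(\ol V)$ has a single generator~$a$.
Put $J=a^M$.
This is a unit on~$V$.

Let~$\xi$ be a valued point of~$\ol V$.
If $|J|<1$ at~$\xi$, then~$\sigma$ induces a lift~$\varphi$ to the tube and $|J|=\rho(\varphi)^M$.
If $|J|=1$, then~$\xi$ does not lift to the tube.
Lemma~\ref{no_equality} applies in both cases, and we find
\begin{equation} \label{two_descriptions}
\begin{aligned}
 \xi\in\cC(F,M)&\iff|\gamma t-t|\le|J|\ \text{ for all roots $t$ of $F$ and all $\gamma$}\\
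 &\iff|\gamma t-t|<|J|\ \text{ for all roots $t$ of $F$ and all $\gamma$}.
\end{aligned}
\end{equation}

The clusters at~$y$ give a factorization $F=\prod_jF_j$ into pairwise coprime monic polynomials.
It is defined over the separable closure of~$k(y)$, because each root lies in one cluster with its full multiplicity.
Hence it is defined over~$L$.
The group $\Gamma=\mathrm{Gal}(L/k(y))$ permutes the factors faithfully.
Let~$\cO'$ be the finite \'etale local $\cO_y$-algebra with residue field~$L$.
By Hensel's lemma the factorization lifts uniquely to~$\cO'$, and~$\Gamma$ permutes the lifted factors.
Consider the monic polynomials
\[
 H_j(Z)=\prod_{t,t'}\Bigl(Z-\frac{t-t'}{J}\Bigr),\qquad
 H_{jk}(Z)=\prod_{t,t''}\Bigl(Z-\frac{J}{t-t''}\Bigr)\quad(j\ne k),
\]
where $t,t'$ run through the roots of~$F_j$ and~$t''$ through those of~$F_k$.
They are defined over~$\cO'$ by universal formulas, since~$J$ and the resultants $\mathrm{Res}(F_j,F_k)$ are units.
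By the definition of clusters, the residues of their coefficients have absolute value at most~$1$.
An element of~$\cO'$ with this property is integral over~$\cO_y^+$: the coefficients of its characteristic polynomial have residues in~$k(y)^+$, so they lie in~$\cO_y^+$.

After shrinking~$\ol V$, we thus have a $\Gamma$-torsor $E\to V$ and a factorization $F=\prod_jF_j$ over~$E$ with invertible resultants, such that~$\Gamma$ permutes the factors faithfully and the coefficients of all~$H_j$ and~$H_{jk}$ are integral over~$\cO(\ol V)$.
Let~$\xi$ be a valued point of~$\ol V$ and choose a $\ol K$-point of~$E$ above it.
By integrality, roots of the same factor have distance at most~$|J|$ at this point, and roots of different factors have distance at least~$|J|$.

If~$\xi$ splits~$E$, every factor is defined over~$K$, so $\xi\in\cC(F,M)$ by the first line of~\eqref{two_descriptions}.
If~$\xi$ does not split~$E$, some~$\gamma$ moves some factor, so $\xi\notin\cC(F,M)$ by the second line.
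Hence~$E$ defines $\cC(F,M)$ on~$\ol V$.
\end{proof}

\begin{theorem} \label{cutoff}
Let~$\ol V$ be a neighborhood of a geometric point~$z$ and $E_0\to V$ a finite \'etale morphism.
Then there are a ramification condition~$\cC$ and a neighborhood $\ol V'\to\ol V$ of~$z$ such that every valued point of~$\ol V'$ belonging to~$\cC$ splits~$E_0$.
\end{theorem}

\begin{proof}
If~$z$ is not a boundary point, $\cO_z$ is strictly henselian and~$E_0$ splits on a neighborhood.
So let~$z$ be a boundary point, and use the notation of Section~\ref{sect:tubes}.
As $k(z)/k(x)$ is separable algebraic, there is a monic separable $P\in k(x)[T]$ of degree $n\ge2$ whose splitting field over~$k(z)$ splits~$E_0$.
Multiplying the roots by a power of~$\varpi$, we make all coefficients but the leading one topologically nilpotent.
We lift them to~$\cO^{\circ\circ}$ and choose a frame whose set~$\Sigma$ contains the lifts.
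Then~$P$ is defined over $\Lambda=R[\Sigma]$.

Let~$\delta$ be the smallest distance between two distinct roots of~$P$ at~$z$, and let $\rho=\max_{f\in\Sigma}|f|$ at~$z$.
Since $\rho^N\to0$, we can choose~$N$ with $\rho^N<\delta^n$.
Take $F\equiv P\bmod\fa^N$ and~$M_0$ as in Proposition~\ref{general_polynomial}, and $M>M_0$ with $\rho^M<\delta$.

We compare the roots at~$z$ as in Krasner's lemma.
A root~$\alpha$ of~$P$ satisfies $|F(\alpha)|\le\rho^N<\delta^n$, so there is a root~$\beta$ of~$F$ with $|\alpha-\beta|<\delta$.
This produces~$n$ roots of~$F$ at mutual distance at least~$\delta$.
Hence every cluster at~$z$ is a single simple root.
An automorphism fixing~$\beta$ moves~$\alpha$ by less than~$\delta$ and therefore fixes it.
So for $y=z$, the field~$L$ of Proposition~\ref{cluster_condition} contains the roots of~$P$ and splits~$E_0$.

Put $\cC=\cC(F,M)$ and let~$E$ be the torsor defining it near~$z$ given by that proposition.
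The pullback of~$E_0$ to~$E$ is split over the henselian ring~$\cO_z$, hence over a neighborhood~$\ol V'$.
A valued point of~$\ol V'$ belonging to~$\cC$ lifts to~$E$, and so it splits~$E_0$.
\end{proof}

\section{Gluing local quotients} \label{sect:gluing}

Let~$\cX$ be a separated Deligne--Mumford stack of finite type over~$R$ with coarse space~$X$.

\begin{definition}
A \emph{system of presentations} of~$\cX$ consists of finitely many charts~$\ol V_i$ covering a model and $G_i$-torsors $W_i\to\cX_{V_i}$ such that~$W_i$ is a scheme finite over~$V_i$.
Write~$\ol V_{ij}$ for the fiber product of~$\ol V_i$ and~$\ol V_j$ over the model, including the case $i=j$.
The system is \emph{compatible} if for every valued point of every~$\ol V_{ij}$, a lift $\Spec K\to\cX$ splits~$W_i$ if and only if it splits~$W_j$.
\end{definition}

We denote by~$\ol W_i$ the normalization of~$\ol V_i$ in~$W_i$.
It is integral over~$\ol V_i$ and restricts to~$W_i$ over~$X$.
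Recall that normalization commutes with \'etale base change \cite[Tag~03GV]{Stacks}.

\begin{proposition} \label{gluing}
Consider a compatible system of presentations, pulled back to a sufficiently fine model~$\ol X'$.
Then there is a quasi-compact Deligne--Mumford stack~$\cX^+$, separated and universally closed over~$\ol X'$, with \'etale atlas $\coprod_i\ol W_i$ and with $\cX^+\times_{\ol X'}X=\cX$ schematically dense in~$\cX^+$.
\end{proposition}

\begin{proof}
Put $W_{ij}=W_i\times_\cX W_j$ and let~$\ol W_{ij}$ be the normalization of~$\ol V_{ij}$ in it.
The morphism $W_{ij}\to W_i\times_XV_j$ is a $G_j$-torsor.
By compatibility and Lemma~\ref{splitting}, on a sufficiently fine model it is trivial \'etale locally on~$\ol V_{ij}$.
It follows that
\begin{equation} \label{extended_torsor}
 \ol W_{ij}\longrightarrow\ol W_i\times_{\ol X'}\ol V_j
\end{equation}
is a $G_j$-torsor, and likewise with~$i$ and~$j$ interchanged.

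Let $\ol V$, $\ol W$ and~$\ol Q$ be the disjoint unions of the $\ol V_i$, the~$\ol W_i$ and the~$\ol W_{ij}$.
Both projections $\ol Q\to\ol W$ are \'etale, and over~$X$ they form the groupoid $Q=W\times_\cX W\rightrightarrows W$.
A scheme~$T$ that is \'etale over~$\ol W$ is integrally closed in its open part~$T_X$.
Since~$\ol Q$ is integral over $\ol V\times_{\ol X'}\ol V$, a morphism $T\to\ol V\times_{\ol X'}\ol V$ with a lift $T_X\to Q$ lifts uniquely to~$\ol Q$.
Applying this to $T=\ol W$, $T=\ol Q$ and $T=\ol Q\times_{\ol W}\ol Q$, we extend the unit, the inverse and the composition.
The groupoid axioms hold by uniqueness.
We set $\cX^+=[\ol W/\ol Q]$.

The morphism $\ol Q\to\ol W\times_{\ol X'}\ol W$ is integral, as both sides are integral over $\ol V\times_{\ol X'}\ol V$.
It is locally of finite type, as~$\ol Q$ is \'etale over~$\ol W$.
So it is finite and~$\cX^+$ is separated.
Finally, $\ol W_j\to\cX^+\times_{\ol X'}\ol V_j$ is surjective, because its pullback to~$\ol W_i$ is~\eqref{extended_torsor}.
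Since $\ol W_j\to\ol V_j$ is integral, $\cX^+\to\ol X'$ is universally closed.
\end{proof}

If~$R$ is excellent and~$\cX$ is reduced, the normalizations are finite and~$\cX^+$ is proper.
In general we have to approximate it.

\begin{corollary} \label{approximation}
If~$\cX$ has a compatible system of presentations, it is a schematically dense open substack of a proper Deligne--Mumford stack over~$R$.
\end{corollary}

\begin{proof}
By \cite[Theorems~C and~D]{Ryd15}, a quasi-compact separated Deligne--Mumford stack over a noetherian algebraic space is the limit of an inverse system of separated Deligne--Mumford stacks of finite type over that space, with affine transition maps.
Write $\cX^+=\lim\cX_\lambda$ over~$\ol X'$ in this way, and replace each~$\cX_\lambda$ by the schematic image of~$\cX^+$.
The image of~$\cX^+$ in~$\cX_\lambda$ is then dense and closed.
Hence~$\cX_\lambda$ is universally closed, and thus proper, over~$\ol X'$.

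Fix an index~$\lambda_0$.
Over~$X$, the structure sheaf of~$\cX$ is an algebra of finite type on~$\cX_{\lambda_0}$, and it is the union of the structure sheaves of the~$\cX_\lambda$.
So $\cX_\lambda\times_{\ol X'}X=\cX$ for large~$\lambda$.
This open substack is schematically dense because it is so in~$\cX^+$.
\end{proof}

\section{Compactification and \'etalification} \label{sect:applications}

\subsection{Compactification}

\begin{theorem} \label{compactification}
Let~$\cX$ be a separated Deligne--Mumford stack of finite type over a noetherian ring~$R$.
Assume that $\dim_R\cX\le d$ and that $d!$ is invertible in~$R$.
Then~$\cX$ is a schematically dense open substack of a proper Deligne--Mumford stack over~$R$.
\end{theorem}

\begin{proof}
We first construct some system of presentations.
Let~$z$ be a geometric point.
The stack~$\cX$ is a finite quotient \'etale locally on~$X$, and~$\cO_z$ is henselian.
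So there are a neighborhood~$\ol V$ of~$z$ and a finite \'etale cover $V'\to V$ of constant positive degree such that $\cX_{V'}=[W'/G]$ with~$W'$ finite over~$V'$.
Then $W'\to\cX_V$ is finite \'etale of constant degree $n\ge1$.
The associated $S_n$-torsor is finite over~$W'$, hence a scheme finite over~$V$.
By Lemma~\ref{compactness} we obtain a system of presentations $(\ol V_i,W_i)$.

Now let~$z$ be a geometric point with a lift to~$\ol V_{ij}$.
Consider the two torsors
\[
 W_i\times_\cX W_j\longrightarrow W_i\times_XV_j,\qquad W_i\times_\cX W_j\longrightarrow V_i\times_XW_j.
\]
Their bases are finite over~$V_{ij}$, so both become trivial over the strict henselization of~$\cO_z$.
Hence there are a neighborhood $\ol V_z\to\ol V_{ij}$ and a finite \'etale surjection $E_z\to V_z$ such that both are trivial after base change to~$E_z$.
If a valued point of~$\ol V_z$ splits~$E_z$, then a lift of it to~$\cX$ splits~$W_i$ if and only if it splits~$W_j$.

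By Theorem~\ref{cutoff}, after shrinking~$\ol V_z$ there is a ramification condition~$\cC_z$ whose valued points on~$\ol V_z$ split~$E_z$.
By Lemma~\ref{compactness}, after refining the model, finitely many of the~$\ol V_z$ cover all the~$\ol V_{ij}$.
Let~$\cC$ be the intersection of the corresponding conditions~$\cC_z$.
Then the system $(\ol V_i,W_i)$ satisfies the compatibility requirement at all valued points belonging to~$\cC$.

Using Lemma~\ref{compactness} once more, we cover a model by finitely many charts~$\ol V'_a$, each mapping to some~$\ol V_{i(a)}$ and carrying a torsor~$E_a$ that defines~$\cC$.
Put
\[
 W'_a=W_{i(a)}\times_{V_{i(a)}}E_a.
\]
This is a torsor over~$\cX_{V'_a}$ and is finite over~$V'_a$.
A lift to~$\cX$ of a valued point of~$\ol V'_a$ splits~$W'_a$ exactly when it splits~$W_{i(a)}$ and the valued point belongs to~$\cC$.
Therefore $(\ol V'_a,W'_a)$ is compatible, and Corollary~\ref{approximation} applies.
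\end{proof}

\begin{corollary}
Let~$\cX$ be as in Theorem~\ref{compactification} and~$\cY$ a separated Deligne--Mumford stack of finite type over~$R$.
Every $R$-morphism $\cX\to\cY$ is the composite of an open immersion into a Deligne--Mumford stack and a proper morphism.
\end{corollary}

\begin{proof}
Let~$\ol\cX$ be a compactification given by the theorem.
The morphism $\cX\to\ol\cX\times_R\cY$ is representable, separated and quasi-finite.
By Zariski's main theorem \cite[Th\'eor\`eme~16.5]{LMB00}, it is an open immersion followed by a finite morphism.
\end{proof}

\begin{corollary}
Let~$R$ be a discrete valuation ring of residue characteristic $p>0$.
Every proper Deligne--Mumford stack of dimension at most $p-2$ over the fraction field of~$R$ is the generic fiber of a proper flat Deligne--Mumford stack over~$R$.
\end{corollary}

\begin{proof}
The stack is of finite type over~$R$ with $\dim_R\le p-1$, so Theorem~\ref{compactification} applies.
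By schematic density the compactification is flat.
The given stack is open, closed and dense in its generic fiber.
\end{proof}

For example, the weighted projective stack $\mathcal P(a_0,\dots,a_n)$ over~$\mathbb Q_p$ has a proper flat Deligne--Mumford model over~$\mathbb Z_p$ whenever $n\le p-2$, no matter how divisible by~$p$ the weights are.

\subsection{\'Etalification}

\begin{theorem} \label{etalification}
Let~$R$ be excellent with $d!$ invertible, and let $\ol Y\to\ol X$ be a morphism of separated algebraic spaces of finite type over~$R$, with~$\ol X$ reduced.
Let $X\subseteq\ol X$ be a dense open with $\dim_RX\le d$ whose preimage~$Y$ is \'etale over~$X$.
Then there is a proper morphism $\cX'\to\ol X$ from a Deligne--Mumford stack, which is an isomorphism over~$X$, such that the normalization of $\ol Y\times_{\ol X}\cX'$ in~$Y$ is \'etale over~$\cX'$.
\end{theorem}

\begin{proof}
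We may enlarge~$\ol X$ to a proper space, blow it up outside~$X$, and replace~$\ol Y$ by the schematic closure of~$Y$ in its pullback.
By \cite[5.7.9]{RG71} we may therefore assume that~$\ol X$ is a model and that $\ol Y\to\ol X$ is flat, hence quasi-finite.

Let~$z$ be a geometric point.
Since~$\cO_z^+$ is henselian, there are a neighborhood~$\ol V_z$ and an open and closed subscheme $\ol P_z\subseteq\ol Y\times_{\ol X}\ol V_z$ that is finite over~$\ol V_z$ and contains the fiber over~$z$.
Its restriction $P_z\to V_z$ is finite \'etale.
By Theorem~\ref{cutoff}, after shrinking~$\ol V_z$ there is a ramification condition whose valued points on~$\ol V_z$ split~$P_z$.
By Lemma~\ref{compactness}, after refining the model, finitely many of the~$\ol P_z$ form an \'etale covering of~$\ol Y$.
Let~$\cC$ be the intersection of the corresponding conditions.

Cover a model by finitely many charts~$\ol V_a$ with torsors~$E_a$ defining~$\cC$.
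They form a compatible system of presentations of~$X$ itself.
A valued point of $\ol V_z\times\ol V_a$ that lifts to~$E_a$ belongs to~$\cC$ and hence splits~$P_z$; here and below, products are taken over the model.
By Lemma~\ref{splitting}, on a sufficiently fine model $P_z\times E_a\to V_z\times E_a$ is split \'etale locally on $\ol V_z\times\ol V_a$.
So the normalization of $\ol P_z\times\ol E_a$ in $P_z\times E_a$ is finite \'etale over $\ol V_z\times\ol E_a$, where~$\ol E_a$ is the normalization of~$\ol V_a$ in~$E_a$.

Let~$\cX'$ be the stack given by Proposition~\ref{gluing} on such a model.
It is proper because~$R$ is excellent and~$X$ is reduced.
The~$\ol E_a$ form an \'etale covering of~$\cX'$, and the $\ol P_z\times\ol E_a$ form an \'etale covering of $\ol Y\times\cX'$.
As normalization commutes with \'etale base change, the theorem follows.
\end{proof}

\begin{thebibliography}{Ryd11b}

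\bibitem[AV02]{AV02}
D.~Abramovich and A.~Vistoli, \emph{Compactifying the space of stable maps}, J. Amer. Math. Soc. \textbf{15} (2002), 27--75.

\bibitem[Ax70]{Ax70}
J.~Ax, \emph{Zeros of polynomials over local fields---the Galois action}, J. Algebra \textbf{15} (1970), 417--428.

\bibitem[CLO12]{CLO12}
B.~Conrad, M.~Lieblich and M.~Olsson, \emph{Nagata compactification for algebraic spaces}, J. Inst. Math. Jussieu \textbf{11} (2012), 747--814.

\bibitem[H\"ub21]{Hue21}
K.~H\"ubner, \emph{The adic tame site}, Doc. Math. \textbf{26} (2021), 873--945.

\bibitem[HT26]{HT26}
K.~H\"ubner and M.~Temkin, \emph{Largeness of the wild locus}, arXiv:2610.11864.

\bibitem[KM97]{KM97}
S.~Keel and S.~Mori, \emph{Quotients by groupoids}, Ann. of Math. \textbf{145} (1997), 193--213.

\bibitem[LMB00]{LMB00}
G.~Laumon and L.~Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem[Nag62]{Nag62}
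M.~Nagata, \emph{Imbedding of an abstract variety in a complete variety}, J. Math. Kyoto Univ. \textbf{2} (1962), 1--10.

\bibitem[RG71]{RG71}
M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971), 1--89.

\bibitem[Ryd11a]{Ryd11a}
D.~Rydh, \emph{Compactification of tame Deligne--Mumford stacks}, preliminary draft, 2011.

\bibitem[Ryd11b]{Ryd11b}
D.~Rydh, \emph{Taming wild ramification with stacks}, slides of a lecture, New York, May 23, 2011.

\bibitem[Ryd15]{Ryd15}
D.~Rydh, \emph{Noetherian approximation of algebraic spaces and stacks}, J. Algebra \textbf{422} (2015), 105--147.

\bibitem[Stacks]{Stacks}
The Stacks Project Authors, \emph{The Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Tem11]{Tem11}
M.~Temkin, \emph{Relative Riemann--Zariski spaces}, Israel J. Math. \textbf{185} (2011), 1--42.

\end{thebibliography}

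\end{document}
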